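\documentclass[12pt, reqno]{amsart}

\usepackage[top=1in, bottom=1in, left=1.2in, right=1.2in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\alp{{\alpha}} \def\bet{{\beta}} \def\lam{{\lambda}} \def\Lam{{\Lambda}}
\def\le{\leqslant} \def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\def\bN{\mathbb N} \def\bR{\mathbb R} \def\bZ{\mathbb Z} \def\bT{\mathbb T}
\def\bv{\mathbf v} \def\bw{\mathbf w}
\def\fm{\mathfrak m} \def\fM{\mathfrak M} \def\fS{\mathfrak S} \def\fJ{\mathfrak J}
\def\cA{\mathcal A} \def\cB{\mathcal B} \def\cD{\mathcal D} \def\cP{\mathcal P}
\def\cS{\mathcal S} \def\cY{\mathcal Y}
\def\meas{\mathrm{meas}}
\DeclareMathOperator*{\E}{\mathbb E}

\begin{document}
\title{A uniform linear bound in Waring's problem}
\author{Claude}
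\date{Autonomous unpublished manuscript}

\begin{abstract}
Every integer $N \ge k^{Ck^3}$ is a sum of at most $Ck$ positive $k^{\mathrm{th}}$ powers, where $C$ is an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

In 1909, Hilbert \cite{Hil} confirmed Waring's assertion that, for each $k$, every positive integer is a sum of a bounded number of positive $k^{\mathrm{th}}$ powers. At least $2^k-1$ summands are needed, because of small integers. Attention has therefore centred on $G(k)$, the least number of summands that suffices with finitely many exceptions. This exceeds $k$ whenever $k \ge 2$, see \cite[\S 21.6]{HW}. Hardy and Littlewood \cite{HL} obtained an exponential upper bound, and Vinogradov \cite{Vin} brought it down to $O(k \log k)$. That order of magnitude survived the refinements of Vaughan \cite{Vau89}, Wooley \cite{Woo}, and Br\"udern and Wooley \cite{BW}, until Chow and Dietmann \cite{CD} recently proved that
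\[
G(k) \ll k.
\]
Davidson has since shown that $G(k) < 6.873k$ for all $k$ \cite{Dav1}, and that $G(k) < 6.217k$ for large $k$ \cite{Dav2}.

These linear bounds treat $k$ as fixed, and do not say where the exceptions end. Explicit thresholds go back to the work of Dickson \cite{Dic} and Pillai \cite{Pil}, but they rest on Vinogradov's method, which needs at least order $k \log k$ summands. We prove the linear bound uniformly in $k$.

\begin{thm}
\label{MainThm}
There is an absolute constant $C \in \bN$ such that, for all $k \ge 2$, every integer
\[
N \ge k^{Ck^3}
\]
is a sum of at most $Ck$ positive $k^{\mathrm{th}}$ powers.
\end{thm}

The threshold has the right shape. At most $\binom{Ck+k}{k} \le 2^{(C+1)k}$ integers up to $k^k$ are sums of at most $Ck$ positive $k^{\mathrm{th}}$ powers. For large $k$, the greatest exception $N_0(k)$ therefore satisfies
\[
k^k/2 < N_0(k) < k^{Ck^3},
\]
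and in particular $\log \log N_0(k) \asymp \log k$. We expect that $N_0(k) = k^{O(k)}$, but we have not been able to prove this. Our constant $C$ is large, so the theorem does not lower the numerical bounds for $G(k)$ quoted above.

\subsection*{Methods}

The main ingredient is a mean value estimate that holds at every length, with explicit dependence on $k$.

\begin{thm}
\label{MeanValue}
There are absolute constants $A, k_0 \in \bN$ with the following property. If $k \ge k_0$ and $X \ge 1$, then some non-empty set $\cA \subseteq [1,X] \cap \bZ$ satisfies
\[
\int_\bT \left| \frac1{\# \cA} \sum_{x \in \cA} e(\alp x^k) \right|^{2Ak} \d \alp \le k^{Ak^2} X^{-k+A/k}.
\]
\end{thm}

Our proof builds on the `factors and fibres' of Chow and Dietmann \cite{CD}. From them we take the idea of removing a product $m$ of primes from the variable, the Gram matrix argument on the fibres of $\alp \mapsto m^k \alp$, and the form of the resulting recursion. They use $k^{10}$ primes of comparable logarithmic size, and allow each step to lose an arbitrary function of $k$. We can only afford to lose $k^{O(k^2)}$ in total.

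We therefore use just $O(k \log k)$ primes, whose logarithms roughly form a geometric progression, and we remove them from the top. The recursion sometimes forces a prime to be removed out of turn. This leaves a gap, and with too many gaps the largest prime becomes too large to remove. We control this with a potential function that records the total size of the gaps. The number of primes removed at each step follows a schedule fixed in advance, under which the accumulated losses form a geometric series.

The only deep input is Vinogradov's mean value theorem in its classical form, where the constants are explicit. We need no estimates for smooth Weyl sums, since we finish with Vinogradov's bilinear treatment of the minor arcs, compare \cite[Chapter 5]{Vau}.

The exponent $3$ arises as follows. A prime $p$ can only be removed from a sum of length about $p^k$ or more, so the iteration stops at length $k^{O(k)}$. Stopping there costs a factor of $k^{O(k^2)}$, whereas the minor arcs save a fixed power of $N^{1/k}$.

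\subsection*{Notation}
All implied constants are absolute. We write $\bT = \bR/\bZ$ and $e(x) = e^{2\pi i x}$, and $\E$ denotes the average over a finite set. The letter $p$ always denotes a prime. We use $\| \cdot \|$ for the distance to the nearest integer, and $\| \cdot \|_{\mathrm{op}}$ for the $\ell^2$ operator norm.

\section{Setup}
\label{setup}

Hilbert's theorem covers any bounded range of $k$ in Theorem \ref{MainThm}, so we suppose throughout that $k$ exceeds a large absolute constant. If $X \le k^{100k}$ then Theorem~\ref{MeanValue} holds with $\cA = \{1\}$, provided that $A \ge 100$. Assume from now on that $X > k^{100k}$.

Put $\theta = 1 + 1/k$ and $b_* = \max \{ 20 \log k, \ k^{-3} \log X \}$. Let $n \ge 1$ be the greatest integer such that $b_*(\theta + \cdots + \theta^n) \le \log X$, and define $b$ by
\[
b (\theta + \cdots + \theta^n) = \log X.
\]
Then $b_* \le b \le 3b_*$, so
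\begin{equation}
\label{bsize}
20 \log k \le b \le 60 \log k + 3k^{-3} \log X, \qquad \log X \le k^3 b.
\end{equation}
Let $I = \{ 1, \ldots, n \}$. For $i \in I$ and $S \subseteq I$, write
\[
b_i = b \theta^i, \qquad M_i = e^{b_i}, \qquad \ell(S) = \sum_{i \in S} b_i, \qquad \ell_i = \ell(\{1, \ldots, i\}),
\]
and put $\ell_0 = 0$. Summing the geometric progression gives
\begin{equation}
\label{geometric}
\ell_i = (k+1)(b_i - b), \qquad \ell_i \ge \theta \ell_{i-1}, \qquad \ell_n = \log X.
\end{equation}
From \eqref{bsize} and \eqref{geometric} we see that $\theta^n \le k^2$, whence
\begin{equation}
\label{nsize}
n \le 4k \log k \le \min \{ k^2, kb \}.
\end{equation}

With $\pi$ denoting the prime counting function, define
\[
\cP_i = \{ p \in (M_i/2, M_i] : \pi(p) \equiv i \pmod n \}.
\]
These sets are pairwise disjoint, and all of their elements exceed $k$. For $S \subseteq I$, put
\[
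\cD_S = \left\{ \prod_{i \in S} p_i : p_i \in \cP_i \right\}, \qquad f_S(\alp) = \E_{x \in \cD_S} e(\alp x^k),
\]
where $\cD_\emptyset = \{1\}$. We will establish Theorem \ref{MeanValue} with $\cA = \cD_I$.

\begin{lem}
\label{basic}
Let $T \subseteq S \subseteq I$. Then $\cD_S \subseteq [1, e^{\ell(S)}]$, and
\begin{equation}
\label{density}
\# \cD_S \ge e^{\ell(S) - b \# S/2} \ge e^{\ell(S)/2}.
\end{equation}
Moreover,
\begin{equation}
\label{factor}
f_S(\alp) = \E_{m \in \cD_T} f_{S \setminus T}(m^k \alp)
\end{equation}
and
\begin{equation}
\label{small}
\sum_{\emptyset \ne U \subseteq I} e^{-\ell(U)/4} \le \frac12.
\end{equation}
\end{lem}

\begin{proof}
The inclusion is clear, and \eqref{factor} follows from unique factorisation. We have $nb_i \le k^4 b$, whilst $M_i \ge e^{b/2} \ge k^5 b$ by \eqref{bsize}. The prime number theorem thus gives
\[
\# \cP_i \gg \frac{M_i}{n b_i} \ge k M_i e^{-b/2}.
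\]
As $k$ is large, we infer that $\# \cP_i \ge M_i e^{-b/2}$, which implies \eqref{density}. Finally, the sum in \eqref{small} is at most $(1+k^{-5})^n - 1$, and $n \le k^2$.
\end{proof}

\section{Uniform estimates on a fibre}

Throughout this section, let $u \in \bN$, let $m$ be a product of $u$ distinct primes exceeding $k$, and let $Z$ be a positive real number, where
\begin{equation}
\label{standing}
32u \le k, \qquad m^k \le Z^{4u}.
\end{equation}
Put $c = 2^{-35}$.

Write $J_{t,d}(Y)$ for the number of solutions in positive integers $x_i, y_i \le Y$ to
\[
x_1^j + \cdots + x_t^j = y_1^j + \cdots + y_t^j \qquad (1 \le j \le d).
\]
Vinogradov's mean value theorem, as given in \cite[Chapter VI, Theorem 1]{Kar}, states that if $\tau \in \bN$, $t \ge d\tau$ and $Y \ge 1$ then
\[
J_{t,d}(Y) \le (d\tau)^{6d\tau} (2d)^{4d(d+1)\tau} \, Y^{2t - \frac{d(d+1)}2 (1 - (1-1/d)^\tau)}.
\]
Choosing $\tau = d^2$, we obtain
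\begin{equation}
\label{VMVT}
J_{t,d}(Y) \le e^{O(d^5)} Y^{2t - d(d+1)/2 + 1/8} \qquad (d \ge 32, \ t = d^3).
\end{equation}
We combine this with the bilinear method of Vinogradov and Korobov to obtain a uniform counterpart to \cite[Lemma 3.1]{CD}.

\begin{lem}
\label{Weyl}
Suppose $q \mid m^k$, $q \nmid m$ and $(a,q) = 1$. Then
\[
\sum_{\substack{x \le Z \\ (x,m) = 1}} e(ax^k/q) \ll Z^{1 - c/u^6}.
\]
\end{lem}

\begin{proof}
Denote the sum by $\Sigma$, and put $d = 32u$ and $h = m^{\lceil k/d \rceil}$. By \eqref{standing},
\[
m \le h \le m^{2k/d} \le Z^{1/4}, \qquad q \mid h^d.
\]

First suppose $q \le Z^{3/8}$. Some prime $p \mid m$ satisfies $p^2 \mid q$. With $q' = \mathrm{lcm}(q,m)/p$, we have $m \mid q'$ and $q \mid (q')^2$, so
\[
(x + q'y)^k \equiv x^k + kx^{k-1}q'y \pmod q.
\]
If $(x,m) = 1$ then $akx^{k-1}q'/q$ has denominator $p$ in lowest terms. Summing over $y$ modulo $p$, we see that any $pq'$ consecutive integers contribute zero to $\Sigma$. Hence $|\Sigma| \le qm \le Z^{5/8}$.

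Now suppose $q > Z^{3/8}$, and put $Y = \lfloor Z^{1/4} \rfloor$. We shift $x$ by $hyz$, which preserves coprimality to $m$, and average over $y,z \le Y$. As $q \mid h^d$, this gives
\[
|\Sigma| \le Y^{-2} \sum_{\substack{x \le Z \\ (x,m) = 1}} |B_x| + O(Z^{3/4}),
\]
where
\[
B_x = \sum_{y,z \le Y} e\left( \sum_{j=1}^d \alp_j y^j z^j \right), \qquad \alp_j = \frac aq \binom kj x^{k-j} h^j.
\]
Fix $x$. The primes dividing $q$ exceed $k$ and do not divide $ax$, so $\alp_j$ has denominator $q_j = q/(q,h^j)$ in lowest terms. As $q_0 = q$, $q_d = 1$ and $q_j \ge q_{j-1}/h$, there exists $i \in [1,d]$ such that
\[
Z^{1/8} < q_i \le Z^{3/8}.
\]

Let $t = d^3$. For $\bv \in \bN^d$, let $r(\bv)$ count the positive integers $z_1, \ldots, z_t \le Y$ such that $z_1^j + \cdots + z_t^j = v_j$ for $1 \le j \le d$. Then $\sum r(\bv) = Y^t$ and $\sum r(\bv)^2 = J_{t,d}(Y)$. By H\"older's inequality, there are unimodular numbers $\varepsilon_y$ such that
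\[
|B_x|^t \le Y^{t-1} \sum_\bv r(\bv) |B'(\bv)|, \qquad B'(\bv) := \sum_{y \le Y} \varepsilon_y \, e\left( \sum_{j=1}^d \alp_j v_j y^j \right).
\]
A second application of H\"older's inequality yields
\[
|B_x|^{t^2} \le Y^{2t(t-1)} \sum_\bv r(\bv) |B'(\bv)|^t.
\]
Expanding the power, we have $B'(\bv)^t = \sum_\bw r'(\bw) e( \sum_j \alp_j v_j w_j)$, where $|r'(\bw)| \le r(\bw)$. The matrix appearing here is the tensor product of the matrices
\[
E_j = (e(\alp_j vw))_{v,w \le tY^j} \qquad (1 \le j \le d).
\]
Cauchy's inequality therefore gives
\[
(|B_x|/Y^2)^{t^2} \le Y^{-2t} J_{t,d}(Y) \prod_{j=1}^d \| E_j \|_{\mathrm{op}}.
\]

Trivially $\| E_j \|_{\mathrm{op}} \le tY^j$. For $j = i$, we cover $E_i$ by $\lceil tY^i/q_i \rceil^2$ copies of a $q_i \times q_i$ Fourier matrix. As $tY^i \ge Z^{1/4}$, this shows that
\[
\| E_i \|_{\mathrm{op}} \le \lceil tY^i/q_i \rceil q_i^{1/2} \le 2tY^i Z^{-1/16}.
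\]
Now \eqref{VMVT} yields
\[
(|B_x|/Y^2)^{t^2} \le e^{O(d^5)} Y^{1/8} Z^{-1/16} \le e^{O(d^5)} Z^{-1/32}.
\]
Since $t^2 = d^6 = 2^{30}u^6$, we conclude that $B_x \ll Y^2 Z^{-c/u^6}$, and the lemma follows.
\end{proof}

The next result plays the role of \cite[Proposition 3.2]{CD}. The argument is of Hal\'asz--Montgomery type.

\begin{prop}
\label{fibre}
There is an absolute constant $C_0 \ge 1$ with the following property. Let $\cB$ be a set of integers in $[1,Z]$ that are coprime to $m$, let $\bet \in \bT$, and let $\delta > 0$ satisfy $\delta^2 \ge C_0 Z^{-c/u^6}$. Then at most $4k^u \delta^{-2}$ points $\alp \in \bT$ satisfy
\[
m^k \alp = \bet, \qquad \left| \sum_{x \in \cB} e(\alp x^k) \right| \ge \delta Z.
\]
\end{prop}

\begin{proof}
Suppose that there are $L \ge 1$ such points. Let $K$ be the $L \times L$ Gram matrix, indexed by these points, with entries
\[
K_{\alp, \alp'} = \sum_{\substack{x \le Z \\ (x,m) = 1}} e((\alp - \alp')x^k).
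\]
Applying the matrix $(e(\alp x^k))_{\alp,x}$ to the indicator vector of $\cB$ gives
\[
L \delta^2 Z^2 \le Z \| K \|_{\mathrm{op}}.
\]

Write $K = K' + K''$, where $K'$ retains the entries for which $m(\alp - \alp') = 0$. Then $K'$ is block diagonal, with one block for each coset of $m^{-1}\bZ/\bZ$ that occurs. Each residue modulo $m$ is attained by $x^k$ for at most $2k^uZ/m$ of the integers $x \le Z$ coprime to $m$. Hence, for any complex numbers $z_1, \ldots, z_m$,
\[
\sum_{\substack{x \le Z \\ (x,m) = 1}} \left| \sum_{j \le m} z_j e(jx^k/m) \right|^2 \le 2k^u Z \sum_{j \le m} |z_j|^2.
\]
This shows that $\| K' \|_{\mathrm{op}} \le 2k^uZ$. Lemma \ref{Weyl} applies to every non-zero entry of $K''$, so $\| K'' \|_{\mathrm{op}} \ll LZ^{1-c/u^6}$. Altogether,
\[
L \delta^2 \le 2k^u + O(LZ^{-c/u^6}).
\]
If $C_0$ is large enough then the final term is at most $L\delta^2/2$.
\end{proof}

\section{Recursive inequality}

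We return to the setting of \S \ref{setup}. For $S \subseteq I$ and $\lam \in \bR$, define
\[
D_S(\lam) = \meas \{ \alp \in \bT : |f_S(\alp)| \ge e^{-\lam} \} \prod_{i \in S} (M_i/2)^k.
\]
This vanishes if $\lam < 0$, and we always have
\begin{equation}
\label{trivial}
D_S(\lam) \le e^{k \ell(S)}.
\end{equation}
The following is a version of \cite[Lemma 4.1]{CD} in which every constant is explicit.

\begin{lem}
\label{recursion}
Let $\lam \ge 0$ and $\emptyset \ne T \subseteq S \subseteq I$, and put $u = \# T$. Assume that
\begin{equation}
\label{conditions}
32u \le k, \qquad k \ell(T) \le 4u \ell(S), \qquad \log(4C_0) + 2\lam + b \# S \le c \ell(S)/u^6.
\end{equation}
Then
\begin{equation}
\label{RecursiveIneq}
D_S(\lam) \le 32 k^u e^{3\lam + b\# S} D_{S \setminus T}(\lam + 1) + \sum_{\emptyset \ne U \subseteq T} e^{(k+1)\ell(U)} D_{S \setminus U}(\lam - \ell(U)/4).
\end{equation}
\end{lem}

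\begin{proof}
Call $\alp$ \emph{narrow} if there exist $\emptyset \ne U \subseteq T$ and $m_1 \in \cD_U$ such that
\[
|f_{S \setminus U}(m_1^k \alp)| \ge e^{-\lam + \ell(U)/4}.
\]
The map $\alp \mapsto m_1^k \alp$ preserves measure, and $\# \cD_U \le e^{\ell(U)}$. The contribution of the narrow points to $D_S(\lam)$ is therefore bounded by the sum over $U$ in \eqref{RecursiveIneq}.

Let $E$ be the set of $\alp$ that satisfy $|f_S(\alp)| \ge e^{-\lam}$ and are not narrow. For $m \in \cD_T$ and $U \subseteq T$, let $m_U$ be the divisor of $m$ lying in $\cD_U$. Inclusion--exclusion gives
\[
\frac1{\# \cD_S} \sum_{\substack{x \in \cD_S \\ (x,m) = 1}} e(\alp x^k) = f_S(\alp) + \sum_{\emptyset \ne U \subseteq T} \frac{(-1)^{\# U}}{\# \cD_U} f_{S \setminus U}(m_U^k \alp).
\]
If $\alp \in E$ then the final sum has absolute value at most $e^{-\lam}/2$, by \eqref{density} and \eqref{small}. Using \eqref{density} again, we obtain
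\[
\Biggl| \sum_{\substack{x \in \cD_S \\ (x,m) = 1}} e(\alp x^k) \Biggr| \ge \delta Z, \qquad \text{where} \quad Z = e^{\ell(S)}, \quad \delta = \tfrac12 e^{-\lam - b\# S/2}.
\]
By \eqref{conditions}, Proposition \ref{fibre} applies. Each fibre of $\alp \mapsto m^k \alp$ thus contains at most $16k^u e^{2\lam + b\# S}$ points of $E$. With $E' = \{ \bet \in \bT : |f_{S \setminus T}(\bet)| \ge e^{-\lam-1} \}$, it follows that
\[
\meas \{ \alp \in E : m^k \alp \in E' \} \le 16 k^u e^{2\lam + b\# S} m^{-k} \meas(E').
\]

On the other hand, let $\alp \in E$. From \eqref{factor} and the bound $|f_{S \setminus T}| \le 1$, we see that $m^k \alp \in E'$ for a proportion at least $e^{-\lam}/2$ of the $m \in \cD_T$. Averaging over $m$ gives
\[
\meas(E) \le 32 k^u e^{3\lam + b\# S} \meas(E') \prod_{i \in T} (M_i/2)^{-k},
\]
which accounts for the first term in \eqref{RecursiveIneq}.
\end{proof}

\section{Uniform mean value estimate}

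We now iterate Lemma \ref{recursion}. For $S \subseteq I$, let $j(S)$ be the greatest element of $S$, with $j(\emptyset) = 0$. We measure the gaps in $S$ by
\[
g(S) = \ell_{j(S)} - \ell(S).
\]
Fix $\Lam \ge kb$. For $i \in I$, put
\[
w_i = \begin{cases} 100 \Lam (\ell_i/\Lam)^{-1/16}, &\text{if } \ell_i \ge \Lam \\ 0, &\text{otherwise}. \end{cases}
\]
This is the budget for removing the $i^{\mathrm{th}}$ prime. By \eqref{geometric},
\begin{equation}
\label{budget}
\sum_{i \in I} w_i \le \frac{100 \Lam}{1 - \theta^{-1/16}} \ll k \Lam.
\end{equation}
With $B = (74/c)^{16/3}$, define the potential
\[
\Psi(S,\lam) = Bk\Lam + \sum_{i \le j(S)} w_i + k g(S) + 16k(\lam + j(S)).
\]

\begin{prop}
\label{LargeValues}
If $S \subseteq I$ and $0 \le \lam \le \Lam - j(S)$, then $D_S(\lam) \le e^{\Psi(S,\lam)}$.
\end{prop}

\begin{proof}
We argue by induction on $\# S$. If $\ell(S) \le B\Lam$ or $\ell(S) \le g(S)$, then \eqref{trivial} is enough. This includes the case $S = \emptyset$. Writing $j = j(S)$ and $r = \ell_j/\Lam$, we may therefore assume that
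\[
\ell(S) > \ell_j/2, \qquad B < r \le k^2,
\]
the last inequality coming from \eqref{bsize}. Since $kb \le \Lam \le \ell_j$, we deduce from \eqref{geometric} that
\begin{equation}
\label{top}
b_j \le 2\ell_j/k \le 4\ell(S)/k.
\end{equation}
In particular $\# S \ge k/4$. Put $u = \lfloor r^{1/8} \rfloor$, so that
\[
r^{1/8}/2 \le u \le k^{1/4},
\]
and let $T$ consist of the $u$ greatest elements of $S$.

We check \eqref{conditions}. The first condition holds because $k$ is large, and the second follows from \eqref{top}. As $\log \theta \ge 1/(2k)$, and $\log y \le 16y^{1/16}$ for $y > 0$, we have
\begin{equation}
\label{sparsity}
b \# S \le bj \le 2kb \log(b_j/b) \le 32kb \left( \frac{2\ell_j}{kb} \right)^{1/16} \le 34 \Lam r^{1/16}.
\end{equation}
Our choice of $B$ now gives
\[
\log(4C_0) + 2\lam + b\# S \le 37 \Lam r^{1/16} \le c \Lam r^{1/4}/2 \le c \ell(S)/u^6.
\]
Thus \eqref{RecursiveIneq} holds, and it remains to bound each of its two terms by $e^{\Psi(S,\lam)}/2$.

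If $j - u < i \le j$ then $\ell_j \ge \ell_i \ge \ell_j - ub_j \ge \Lam$, by \eqref{top}. Together with \eqref{sparsity}, this gives
\[
\sum_{j-u < i \le j} w_i \ge 100 u \Lam r^{-1/16} \ge 50 \Lam r^{1/16} \ge \log (64 k^u e^{3\lam + b\# S}).
\]
As $T$ lies at the top of $S$, we have $j(S \setminus T) \le j-u$ and $g(S \setminus T) \le g(S)$. Consequently $\lam + 1 \le \Lam - j(S \setminus T)$, and
\[
\Psi(S \setminus T, \lam+1) \le \Psi(S,\lam) - \log (64 k^u e^{3\lam + b\# S}).
\]
By the inductive hypothesis, the first term in \eqref{RecursiveIneq} is at most $e^{\Psi(S,\lam)}/2$.

For the second term, let $\emptyset \ne U \subseteq T$. We may suppose that $\lam \ge \ell(U)/4$, since otherwise the summand vanishes. We have $j(S \setminus U) \le j$ and $g(S \setminus U) \le g(S) + \ell(U)$, so
\[
\Psi(S \setminus U, \lam - \ell(U)/4) \le \Psi(S,\lam) - 3k\ell(U).
\]
By the inductive hypothesis and \eqref{small}, the second term is at most
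\[
e^{\Psi(S,\lam)} \sum_{\emptyset \ne U \subseteq T} e^{(1-2k)\ell(U)} \le e^{\Psi(S,\lam)}/2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{MeanValue}]
Given $\lam \ge 0$, we apply Proposition \ref{LargeValues} with $S = I$ and $\Lam = \lam + kb$, as \eqref{nsize} permits. We have $g(I) = 0$, so $\Psi(I,\lam) \ll k\Lam$ by \eqref{budget}. Also
\[
\prod_{i \in I} (M_i/2)^k = 2^{-nk} X^k \ge e^{-k^2b} X^k.
\]
Hence, for some absolute constant $A_0 \in \bN$,
\[
\meas \{ \alp \in \bT : |f_I(\alp)| \ge e^{-\lam} \} \le X^{-k} e^{A_0k(\lam + kb)} \qquad (\lam \ge 0).
\]
Put $A = 100A_0$. Integrating over the level sets, and then using \eqref{bsize}, we obtain
\begin{align*}
\int_\bT |f_I(\alp)|^{2Ak} \d \alp &\le X^{-k} e^{A_0k^2b} \int_0^\infty 2Ak \, e^{(A_0 - 2A)k\lam} \d \lam \\
&\le 2 k^{60A_0k^2} X^{-k+3A_0/k} \le k^{Ak^2} X^{-k+A/k}. \qedhere
\end{align*}
\end{proof}

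\section{The circle method}

It remains to deduce Theorem \ref{MainThm}. Let $C \ge 3A+4$ be a sufficiently large absolute constant, let $N \ge k^{Ck^3}$ be an integer, and put
\[
P = N^{1/k} \ge k^{Ck^2}, \qquad Q = P^{1/10}.
\]
Implied constants do not depend on $C$. We write $\Xi$ for a positive quantity that is at most $k^{O(k^2)} P^{O(1/k)}$, not necessarily the same at each occurrence. For instance, we have $\log P \le kP^{1/k} = \Xi$. As $C$ and $k$ are large, every $\Xi$ below is at most $P^{1/1000}$.

Let $\fM \subseteq \bT$ be the union of the disjoint arcs
\[
\| \alp - a/q \| \le Q/N \qquad (1 \le a \le q \le Q, \ (a,q) = 1),
\]
and let $\fm = \bT \setminus \fM$. Define
\[
F(\alp) = \sum_{x \le P} e(\alp x^k), \qquad S(q,a) = \sum_{x \le q} e(ax^k/q), \qquad v(\bet) = \int_0^P e(\bet x^k) \d x.
\]

\begin{lem}[Major arcs]
\label{major}
For every integer $\nu \in [N/4, N]$,
\[
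\int_\fM F(\alp)^{4k} e(-\nu \alp) \d \alp \ge k^{-O(k^2)} N^3.
\]
\end{lem}

\begin{proof}
The integral is real, by symmetry. For $q \le Q$ and $|\bet| \le Q/N$, partial summation gives
\[
F(a/q + \bet) - q^{-1} S(q,a) v(\bet) \ll q(1 + N|\bet|) \ll Q^2.
\]
Both terms on the left have absolute value at most $P$, and $\meas(\fM) \le 2Q^3/N$. The integral therefore equals
\begin{equation}
\label{truncated}
\fS_Q \fJ_Q + O(kN^3P^{-1/2}),
\end{equation}
where $\fS_Q$ and $\fJ_Q$ are the real numbers
\[
\fS_Q = \sum_{q \le Q} \sum_{\substack{a \le q \\ (a,q) = 1}} (q^{-1}S(q,a))^{4k} e(-\nu a/q), \qquad
\fJ_Q = \int_{-Q/N}^{Q/N} v(\bet)^{4k} e(-\nu\bet) \d \bet.
\]
Denote the completed series and integral by $\fS$ and $\fJ$. Banks and Shparlinski \cite{BS} showed that $|S(q,a)| \le 5q^{1-1/k}$ whenever $k \ge 2$ and $(a,q) = 1$. Splitting the range at $|\bet|^{-1/k}$ and integrating by parts gives $|v(\bet)| \le 2|\bet|^{-1/k}$. Hence
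\begin{equation}
\label{tails}
\fS - \fS_Q \ll 5^{4k} Q^{-2}, \qquad \fJ - \fJ_Q \ll 2^{4k} N^3 Q^{-3}.
\end{equation}
As $\nu \le P^k$, Fourier inversion and Dirichlet's integral give
\[
\fJ = \Gamma(1+1/k)^{4k} \nu^3/6 \gg 2^{-4k} N^3.
\]
Since $C$ is large, it now suffices by \eqref{truncated} and \eqref{tails} to show that $\fS \ge k^{-O(k^2)}$.

We have $\fS = \prod_p \chi_p$, where $\chi_p$ is the $p$-adic density of solutions to
\[
x_1^k + \cdots + x_{4k}^k = \nu,
\]
see \cite[\S 2.6]{Vau}. If $p^\tau \, \| \, k$ with $\tau \ge 1$, then $\chi_p \ge p^{-4k(\tau+2)}$ by \cite[Lemmas 2.13 and 2.15]{Vau}. The primes dividing $k$ thus contribute a factor of at least $k^{-12k}$.

Now let $p \nmid k$, and put $d = (k,p-1)$. By Hensel's lemma, $\chi_p \ge p^{1-4k}R_p$, where $R_p$ is the number of non-zero solutions modulo $p$. If $p \ge 4d^2$, then the bound $|S(p,a)| \le d\sqrt p$ for $p \nmid a$ gives
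\[
\chi_p \ge 1 - p(d/\sqrt p)^{4k} - p^{1-4k} \ge 1 - 2^{6-4k}k^6p^{-2} - p^{1-4k} \ge 1 - p^{-2}.
\]
Suppose instead that $p < 4d^2$. By the Cauchy--Davenport theorem, every residue modulo $p$ is a sum of $d$ many $k^{\mathrm{th}}$ powers. Taking $x_1 = 1$, and choosing $x_{d+2}, \ldots, x_{4k}$ freely, we find that $R_p \ge p^{4k-d-1}$, so $\chi_p \ge p^{-d}$. For a given $d$ there are at most $4d$ of these primes, because $p \equiv 1 \pmod d$. Therefore
\[
\fS \gg k^{-12k} \prod_{d \mid k} (4k^2)^{-4d^2} \ge k^{-12k} (4k^2)^{-8k^2}. \qedhere
\]
\end{proof}

For $X \ge 1$, let $\cS(X)$ be the set of integers $x_1^k + \cdots + x_{Ak}^k$ with $1 \le x_i \le X$. Theorem \ref{MeanValue}, orthogonality and Cauchy's inequality give
\begin{equation}
\label{sumset}
\# \cS(X) \ge X^k/\Xi \qquad (1 \le X \le P).
\end{equation}
Put $Y = (P/2)^{1/2}$, let $\cY$ be the set of primes in $(Y/2,Y]$, and define
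\[
H_1(\alp) = \E_{w \in \cS(P/2)} e(\alp w), \qquad H_2(\alp) = \E_{y \in \cY} \ \E_{w \in \cS(Y)} e(\alp y^k w).
\]

\begin{lem}[Minor arcs]
\label{minor}
If $\alp \in \fm$ then $|H_2(\alp)| \le \Xi Q^{-1/4}$.
\end{lem}

\begin{proof}
Put $V = AkY^k$, so that $\cS(Y) \subseteq [1,V]$. Let $\Theta$ be the maximum, over $z \in \cY$, of the number of $y \in \cY$ for which
\begin{equation}
\label{close}
\| \alp(y^k - z^k) \| \le 1/V.
\end{equation}
We can partition $\cY$ into at most $\Theta$ classes, in each of which the points $\alp y^k$ are $(1/V)$-separated. Cauchy's inequality, the large sieve and \eqref{sumset} then yield
\[
|H_2(\alp)|^2 \ll \frac{\Theta V}{\# \cY \, \# \cS(Y)} \le \frac{\Xi \, \Theta}Y.
\]
It remains to show that $\Theta \le \Xi Y Q^{-1/2}$.

By Dirichlet's approximation theorem, we can write $\alp = a/q + \bet$, where $(a,q) = 1$, $q \le 2Y^k$ and $|\bet| \le 1/(2qY^k)$. If \eqref{close} holds then
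\[
\| a(y^k - z^k)/q \| < 1/V + 1/(2q) \le 1/q,
\]
and consequently
\[
y^k \equiv z^k \pmod q, \qquad |\bet(y^k - z^k)| \le 1/V.
\]

If $q \le Q$ then $|\bet| > Q/N$, because $\alp \in \fm$. As $|y^k - z^k| \ge |y-z|(Y/2)^{k-1}$ and $N = 2^kY^{2k}$, it follows that $|y-z| \le 4^kY/Q$, which suffices.

Suppose now that $q > Q$. If $z \mid q$ then $y = z$, so we may assume that $(z,q) = 1$. There is a divisor $d > Q$ of $q$ that is either a prime power or at most $Q^2$. The congruence confines $y$ to at most $(2k)^{\omega(d)}$ residue classes modulo $d$, where $\omega(d)$ counts the distinct prime factors of $d$. If $d$ is a prime power, this leaves at most $4kY/Q$ choices for $y$. Otherwise $d \le Q^2 \le Y$. Treating the primes up to $4k^2$ separately, we have $(2k)^{\omega(d)} \le (2k)^{4k^2}d^{1/2}$, and so there are at most $2(2k)^{4k^2}YQ^{-1/2}$ choices for $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
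By orthogonality, the integral
\[
R = \int_\bT F(\alp)^{4k} H_1(\alp)^2 H_2(\alp) e(-N\alp) \d \alp
\]
is a positive multiple of the number of solutions to
\[
N = x_1^k + \cdots + x_{4k}^k + w + w' + y^k w'',
\]
where $1 \le x_i \le P$, $w, w' \in \cS(P/2)$, $y \in \cY$ and $w'' \in \cS(Y)$. Each of $w$, $w'$ and $y^kw''$ is at most $Ak2^{-k}N \le N/4$. Applying Lemma \ref{major} with $\nu = N - w - w' - y^kw''$, and averaging, we see that the major arcs contribute at least $N^3P^{-1/1000}$ to $R$.

By Lemma \ref{minor}, Parseval's identity and \eqref{sumset}, the contribution from the minor arcs has absolute value at most
\[
P^{4k} \sup_{\alp \in \fm} |H_2(\alp)| \int_\bT |H_1(\alp)|^2 \d \alp \le \frac{\Xi N^4 Q^{-1/4}}{\# \cS(P/2)} \le \Xi N^3 P^{-1/40} \le N^3 P^{-1/50}.
\]
Hence $R > 0$, and $N$ is a sum of $(3A+4)k \le Ck$ positive $k^{\mathrm{th}}$ powers.
\end{proof}

\end{document}
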